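# Optimal partial regularity of generic mean curvature flow in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every level set of the level-set mean curvature flow in $\mathbb R^{n+1}$ is smooth outside a closed set of parabolic Hausdorff dimension at most $n-1$, and satisfies Brakke's inequality with equality. At every point it has a tangent flow of multiplicity one. There is no restriction on dimension, convexity, curvature or entropy.

## 1. Introduction

Let $n\ge2$, let $u_0\in C^\infty(\mathbb R^{n+1})$ be constant outside a compact set, and let $u$ be the viscosity solution [ES1] of
$$\partial_tu=|Du|\operatorname{div}(Du/|Du|),\qquad u(\cdot,0)=u_0 .$$
Every smooth closed embedded hypersurface is a regular level of some such $u_0$. Statements about almost every level of $u$ are thus statements about generic initial data.

One expects the singular set to have parabolic Hausdorff dimension at most $n-1$. The whole space-time track has dimension $n+2$. The obstacle is the possibility of tangent flows with higher multiplicity, the subject of Ilmanen's multiplicity one conjecture [I2].

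**Previous results.**

* In all dimensions, Evans–Spruck [ES4] and Ilmanen [I1], using Brakke's regularity theorem [Bra], showed that a generic flow is smooth $\mathcal H^n$-almost everywhere at almost every time. To my knowledge this is the best unconditional result for $n\ge3$.
* For $n=2$, Bamler–Kleiner [BK] proved the multiplicity one conjecture and the optimal dimension bound, even without genericity. Sun–Wang–Xue [SWX] give another proof at the first singular time.
* For mean convex flows, White [W2] proved the bound $n-1$, and Metzger–Schulze [MS] proved equality in Brakke's inequality ("no mass drop"). Payne [P] relates mass drop to multiplicity in general.
* Chodosh–Mantoulidis–Schulze [CMS] prove generic regularity for $3\le n\le5$ under low-entropy assumptions. Han–Wang [HW] prove multiplicity one at the first singular time for $n\ge3$, assuming $\sup_t\int|A|^n<\infty$.

The following theorem is new for $n\ge3$.

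**Theorem 1.** *For almost every $a\in\mathbb R$, the sets $\Gamma_t=\{u(\cdot,t)=a\}$ and the measures $\mu_t=\mathcal H^n\llcorner\Gamma_t$ have the following properties.*

*(i) The track $\{u=a\}$ is a smooth mean curvature flow outside a closed set of parabolic Hausdorff dimension at most $n-1$.*

*(ii) $\mu_t$ is an integral Brakke flow without mass drop. For all $0\le t_1<t_2$ and all $\phi\in C_c^2(\mathbb R^{n+1}\times[0,\infty))$,*
$$\mu_{t_2}(\phi)-\mu_{t_1}(\phi)=\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+\langle D\phi,\vec H\rangle-\phi|\vec H|^2\big)\,d\mu_t\,dt .$$

*(iii) Let $X_0$ be any point of the track at positive time. Let $G\subset(0,\infty)$ be measurable with $\limsup_{S\to\infty}|G\cap[0,S]|/S>0$. Then there are $s_j\in G$, $s_j\to\infty$, such that the parabolic dilations about $X_0$ by $e^{s_j/2}$ converge to a tangent flow of multiplicity one. For $t<0$ it equals $\mathcal H^n\llcorner\sqrt{-t}\,\Sigma$, where $\Sigma$ is a self-shrinker that is smooth outside a closed set of dimension at most $n-7$ (empty if $n\le6$).*

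The bound in (i) is sharp: thin tubes around a round $S^{n-1}\subset\mathbb R^{n+1}$ collapse onto $(n-1)$-spheres. Part (iii) is weaker than the full multiplicity one conjecture for generic data. At a point with non-unique tangent flows, it does not exclude higher multiplicity along a sparse sequence of scales.

**Method.** In proving the equivalence of the definitions of Brakke flow, Lahiri [L, Prop. 4.3] treats the defect in a one-sided evolution inequality as a positive functional. It is then a Radon measure, and one test function controls it on the whole set where that function is positive. We apply this idea to prove (ii). A similar positive defect appears in a Caccioppoli estimate for bounded functions of a Jacobi field (Lemma 4).

The argument has three steps.

1. By the coarea formula, the Jacobi field $w=1/|Du|$ is integrable on almost every level. At *every* point, this bounds the relevant Gaussian integral of $E=|A|^2+|\nabla\log w|^2$ over $S$ logarithmic scales by $CS$.
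2. As in [BK], sheets can approach each other only through curvature at necks. Higher multiplicity on a positive fraction of $S$ scales requires neck curvature at least $cS$.
3. Small necks carry an arbitrarily small fraction of $E$, up to errors controlled by Huisken's formula (Proposition 7).

Step 3 is the main new estimate. A slowly moving neck converges to a stationary varifold of unknown regularity. Lemma 4 provides cutoff functions that split off from it a stationary piece that is stable up to a constant. If this piece is unstable, $w$ grows on an area much larger than the neck. If it is stable, its curvature is dominated by larger scales.

## 2. Conventions and cited results

Until Section 7 we work in $\mathbb R^{m+1}$, $m\ge3$. A *flow* is a smooth mean curvature flow $M_t$ of entire graphs with bounded derivatives of every positive order and with entropy at most $\Lambda$. Only $\Lambda$ is uniform. It gives $\mathcal H^m(M_t\cap B_r)\le Cr^m$. Unless stated otherwise, constants depend only on $m$ and $\Lambda$.

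The velocity is $-H\nu$, and $A=D\nu$ has eigenvalues $A_i$. We write $\Box=\partial_t-\Delta$ and $Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. The symbol $\iint$ denotes integration against $d\mathcal H^m\,dt$ over the flow.

A *Jacobi field* is a positive solution of $\Box w=|A|^2w$. With $\ell=\log w$,
$$\Box\ell=E:=|A|^2+|\nabla\ell|^2 .\tag{1}$$
For $\tau=t_0-t$ and $\Phi=(4\pi\tau)^{-m/2}e^{-|x|^2/4\tau}$, the weighted monotonicity formula [EH] is
$$\frac d{dt}\int f\Phi=\int(\Box f-fH_*^2)\Phi,\qquad H_*=H-\frac{\langle x,\nu\rangle}{2\tau}.\tag{2}$$

We use standard varifold theory [Si], the parabolic Harnack inequality, and the following results.

**(R1)** [I1, W3] A sequence of flows subconverges, as measures at each time, to an integral Brakke flow. The Gaussian density $\Theta$ is upper semicontinuous under convergence of Brakke flows, so $\Theta\ge1$ at limits of points of the flows. Near a point with $\Theta=1$, the flows converge smoothly with one sheet.

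**(R2)** [SS, Wi] Consider stationary integral $d$-varifolds in a Riemannian $(d+1)$-manifold that have stable regular part and $\mathcal H^{d-1}$-null singular set. Their singular sets have dimension at most $d-7$. A sequence of them with locally bounded mass subconverges to another one. Away from the singular set of the limit, the convergence is smooth, possibly with several sheets.

**(R3)** [W1] A tangent flow equals $\sqrt{-t}\,V$ for $t<0$. Its set $\{\Theta\ge\Theta(0)\}$ lies in $P\times\mathbb R$, where $P$ is the subspace of translations preserving $V$. It lies in $P\times\{0\}$ unless $V$ is a cone.

## 3. Touching balls

For $x\ne y$ in $M_t$, put $z=x-y$, $d=|z|$, $\hat z=z/d$ and, in this section only, $c=\langle\hat z,\nu(x)\rangle$. Define
$$k_\pm(x,t)=\sup_y\,(\pm2c/d)_+,\qquad K=k_++k_- .$$
The numbers $1/k_\pm$ are the radii of the largest balls touching $M_t$ at $x$ from the two sides. In particular $|A|\le\sqrt m\,K$. The next lemma builds on the two-point computations of [An, Bre, BK]. The two one-sided radii are also used in [HW].

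**Lemma 2.** *There are $\delta_0\in(0,1/4)$ and a function $k$ with $K/4\le k\le K$ such that, with the* neck set *$\mathcal N=\{|A|\ge\delta_0K\}$, the following hold in distributions. We have $\Box K\le|A|^2K$, and where $K>0$,*
$$\Box\log K\le|A|^2-|\nabla\log K|^2,\tag{3}$$
$$\Box\log k\le C|A|^2\,1_{\mathcal N}.\tag{4}$$

*Proof.* Fix a small angle $\theta_0$. Choose a smooth odd $f$ with $f(c)=2c$ for $0\le c\le\cos\theta_0$, such that $F=\log f$ satisfies $0\le F'\le1/c$ and $|F''|\le C\theta_0^{-2}$ for $c\ge\cos\theta_0$, and $F'=0$ for $c\ge\cos(\theta_0/2)$. Put $k=\sup_y|f(c)|/d$. Then $K/4\le k\le K$ and $|A_i|\le k$.

These suprema range over functions that are locally uniformly $C^2$ in $(x,t)$. To see this, parametrize $y$ by its displacement from $x$ in the base of the graph and use Taylor's theorem. So $k_\pm$ and $k$ are semiconvex, and the singular parts of their Laplacians are nonnegative. It therefore suffices to work at points of twice differentiability.

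*A general formula.* Suppose $\varphi(x,t)\ge\Psi(x-y,\nu(x))$ locally, with equality at a pair $x\ne y$. Then $\Psi_z$ is normal to $M_t$ at $y$. Take orthonormal tangent bases $e_i$ at $x$ and $e_i'$ at $y$, and put $v_i=e_i-e_i'$. Apply $\partial_t-\sum_i(\partial_{x_i}+\partial_{y_i})^2$ in normal coordinates. Since $\Box x=0$ and $\Box\nu=|A|^2\nu$,
$$\Box\varphi\le|A|^2\langle\Psi_\nu,\nu\rangle-\sum_i\frac{d^2}{d\epsilon^2}\Big|_{0}\Psi(z+\epsilon v_i,\ \nu+\epsilon Ae_i).\tag{5}$$

*Proof of (3).* Let $B=k_+\mathrm{Id}-A\ge0$. We claim that for every tangent vector $v$,
$$\Box k_+\le|A|^2k_+-4\nabla_vk_++2B(v,v).\tag{6}$$
This is clear where $k_+=0$, since $k_+$ has a minimum there.

Suppose that $k_+>0$ is attained at $y\ne x$. Take $\Psi=\log(2\langle z,\nu\rangle/|z|^2)$. The normal at $y$ is the reflection of $\nu$ in $\hat z^\perp$. Let $e_i$ be principal directions and $e_i'$ their reflections, so that $v_i=2\hat z_i\hat z$. Up to a constant, the function differentiated in (5) is $\log(c+\epsilon A_i\hat z_i)-\log(1+2\epsilon\hat z_i/d)$. As $k_+=2c/d$,
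$$\nabla_i\log k_+=-\frac{\hat z_i}c(k_+-A_i),\qquad\Box\log k_+\le|A|^2-\sum_i\frac{\hat z_i^2}{c^2}(k_+^2-A_i^2).\tag{7}$$
With $q_i=-k_+\hat z_i/c$, this gives $\nabla k_+=Bq$ and $\Box k_+\le|A|^2k_+-2B(q,q)$. Now (6) follows from $B(q-v,q-v)\ge0$.

Otherwise the supremum is reached as $y\to x$, so $k_+=A_1$, the largest eigenvalue. At distance $\epsilon$ along the geodesic in direction $e_1$,
$$2c/d=A_1+\tfrac\epsilon3\nabla_1A_{11}+O(\epsilon^2).$$
Hence $\nabla_1A_{11}=0$. Extend $e_1$ to a vector field $e$ with $\nabla_1e=v$ and $\nabla_ie=0$ for $i>1$ at our point. The function $B(e,e)$ has a minimum there, and $B(e_1,\cdot)=0$. The first-order condition gives $\nabla k_+=\nabla A_{11}$, so Codazzi's equation gives $\nabla_1B(e_1,v)=-\nabla_vk_+$. Since $(\nabla_t-\Delta)A=|A|^2A$, the inequality $\Box(B(e,e))\le0$ reads
$$\Box k_+-|A|^2k_+\le4\nabla_1B(e_1,v)+2B(v,v).$$
This is (6).

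Adding (6) to its counterpart for $-\nu$ gives $\Box K\le|A|^2K-4\nabla_vK+2K|v|^2$. Take $v=0$ for the first assertion and $v=\nabla K/K$ for (3).

*Proof of (4).* Suppose the supremum defining $k$ is reached as $y\to x$. Then $|A|\ge k$, so the point lies in $\mathcal N$. For a suitable orientation, the preceding argument gives (6) for $k$. Taking $v=\nabla k/2k$ and using $B\le2k$ gives $\Box\log k\le|A|^2$.

Otherwise it is attained at some $y\neq x$. Orient so that $c=\cos\theta>0$. If $\theta\ge\theta_0$, then (7) holds for $k$. Since $\sum\hat z_i^2/c^2=\tan^2\theta$, its right side is at most $|A|^2$, and is negative outside $\mathcal N$ if $\delta_0$ is small.

Let $\theta<\theta_0$, and take $\Psi=F(\langle\hat z,\nu\rangle)-\log|z|$. The normal at $y$ is proportional to $\hat z-F'(c)(\nu-c\hat z)$. It is obtained from $\nu$ by a rotation through $\theta+\theta'$ in the plane of $\nu$ and $\hat z$, where $\tan\theta'=F'\sin\theta$ and so $0\le\theta'\le\theta$. Take $e_1$ in this plane, and let $e_i'$ be the rotated basis. Then $v_i=0$ for $i>1$. The vector $v_1$ has length $2\sin\frac{\theta+\theta'}2$, and its component orthogonal to $\hat z$ has length at most $\theta^2$.

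The second derivative of $-\log|z|$ along $v_1$ is therefore at least $\theta^2/2d^2$. Along each line in (5),
$$|\dot c|\le\theta^3/d+\theta|A|,\qquad|\ddot c|\le C(\theta^4/d^2+|A|^2).$$
So the terms involving $F$ are bounded by $C(\theta^4/d^2+|A|^2)$, with $C$ independent of $\theta_0$. They vanish if $\theta<\theta_0/2$. For small $\theta_0$, using $k\le2/d$, we obtain
$$\Box\log k\le-\theta^2k^2/16+C|A|^2\,1_{\{\theta\ge\theta_0/2\}}.$$
This gives (4) if $\delta_0$ is small. ∎

The next lemma is a form of Brakke's expanding holes argument [Bra].

**Lemma 3.** *There is $\varepsilon>0$ with the following property. Let $X$ be a point of a flow defined in $Q_{r/\varepsilon}(X)$, with*
$$K(X)\le\varepsilon/r,\qquad\iint_{Q_{r/\varepsilon}(X)}H^2\le\varepsilon r^m .$$
*Then in $Q_{2r}(X)$ the flow is a single graph over its tangent plane at $X$, with slope at most $1/10$ and $|A|\le1/r$. In particular $K\le C/r$ in $Q_r(X)$.*

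*Proof.* Take $r=1$, $X=0$, and counterexamples with $\varepsilon\to0$. By the evolution equation for area, they subconverge to a static flow given by a stationary integral varifold $V$. By (R1), $V\ne0$.

Let $h=\langle x,\nu(X)\rangle$. Comparison with the two touching spheres of radius $1/\varepsilon$ gives
$$|h|\le\varepsilon(|x|^2/2+mt)\qquad\text{on }M_t,\ 0\le t\le1 .$$
So $V$ is a hyperplane with constant integer multiplicity. By (R1), it suffices to show that the multiplicity is one.

Let $\psi=t^{-m/2}\chi^4(|x|/\sqrt t)$, where $\chi\ge0$ is smooth, constant near $0$, supported in $[0,1)$, and normalized by $\int_{\mathbb R^m}\psi=1$. We have $\partial_t\psi=-(m\psi+\langle x,D\psi\rangle)/2t$. The first variation formula for the field $\psi x$ therefore gives
$$\begin{aligned}\frac d{dt}\int\psi&=-\int(\psi H+\langle D\psi,\nu\rangle)\Big(H+\frac{\langle x,\nu\rangle}{2t}\Big)\\&\le t^{-m/2}\int\Big(-\tfrac12\chi^4H^2+Ct^{-2}\chi^2\langle x,\nu\rangle^2\Big).\end{aligned}$$
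Here $|\langle x,\nu\rangle|\le|h|+|x||\nabla h|$. Since $|\Delta h|\le|H|$,
$$\int\chi^2|\nabla h|^2\le4\int h^2|\nabla\chi|^2+2\int\chi^2|hH| .$$
Young's inequality now yields
$$\frac d{dt}\int\psi\le Ct^{-m/2-2}\int_{B_{\sqrt t}}h^2\le C\varepsilon^2 .$$
As $\int\psi\to1$ for $t\downarrow0$, the multiplicity is one. ∎

## 4. Static limits

We treat two cases together. For $\alpha=0$, let $N_s=M_s$. For $\alpha=1$, let $N_s=e^{s/2}M_{t_0-e^{-s}}$, up to a shift of $s$. Put
$$\omega=e^{-\alpha|x|^2/4},\qquad H_\alpha=H-\tfrac\alpha2\langle x,\nu\rangle,\qquad\Box_\alpha=\partial_s-\omega^{-1}\operatorname{div}(\omega\nabla\,\cdot\,).$$
Geometric quantities now refer to $N_s$, and $\partial_s$ is the normal time derivative. Let $\xi=\log\max(K,1)$. By (1) and (3),
$$\Box_\alpha\ell=E,\qquad\Box_\alpha\xi\le|A|^2-|\nabla\xi|^2.\tag{8}$$

Call a sequence $N^i$, with Jacobi fields $w_i$, *quiet* if it is defined on $[-3,T_i+3]$, where $T_i\to\infty$, and
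$$T_i\int_{-3}^{T_i+3}\!\!\int_{B_R}H_\alpha^2\to0\qquad\text{for every }R .$$
For a time-independent ambient cutoff $\zeta$,
$$\frac d{ds}\int\zeta^2f\omega=\int\Big(\zeta^2\Box_\alpha f-2\zeta\langle\nabla\zeta,\nabla f\rangle-f\big(\zeta^2H_\alpha^2+H_\alpha\langle D\zeta^2,\nu\rangle\big)\Big)\omega.\tag{9}$$

**Lemma 4 (defect measure).** *Consider a quiet sequence. Let $\beta(x)=(1+e^{-x})^{-1}$ and $0<\gamma\le1/4$. Let $f=\beta(\gamma h)$, where $h$ is $\ell$ or $\ell-\xi$, plus any constant. Then on every unit time interval $I$,*
$$\int_I\int_{B_R}|\nabla f|^2\le C_R\gamma\qquad\text{for large }i.$$

*Proof.* By (8), $\Box_\alpha h\ge\frac12|\nabla h|^2$ in both cases. Since $|\beta''|\le\beta'\le1/4$,
$$\Box_\alpha f\ge\tfrac\gamma4\beta'|\nabla h|^2\ge\gamma^{-1}|\nabla f|^2 .$$
So the defect $\Box_\alpha f$ is a positive Radon measure. Test it in (9) with one cutoff $\zeta$ that equals $1$ on $B_R$. Since $0\le f\le1$,
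$$\gamma^{-1}\iint\zeta^2|\nabla f|^2\omega\le C_R+\iint\zeta^2|\nabla f|^2\omega .$$
Absorb the last term. ∎

Taking $f=1$ in (9) shows that the mass of any test function oscillates by $o(1)$ over the whole time interval. By Allard's compactness theorem, a subsequence of a quiet sequence therefore converges, uniformly in $s$, to one integral varifold $V$, which is stationary for the weight $\omega$.

Let $\operatorname{Reg}V$ be the set where $V$ is smooth *with multiplicity one*. Define $K$ and $\xi$ on it by taking suprema over $\operatorname{spt}V$. The following hold uniformly for $s\in[-2,T_i+2]$.

**(S1)** By (R1), $N_s^i\to\operatorname{spt}V$ locally in Hausdorff distance, and smoothly with one sheet near compact subsets of $\operatorname{Reg}V$. We use these graphs to regard functions on $N^i_s$ as functions on such compact subsets. There $K_i\to K$ uniformly.

**(S2)** Suppose $x_i\in N^i_{s_i}$, $x_i\to x$ and $K_i(x_i,s_i)\le L$. Lemma 3 applies with $r=c/(1+L+\alpha|x|)$, because $H^2\le2H_\alpha^2+\alpha|x|^2$. So $\operatorname{spt}V\cap B_r(x)$ lies in one component of $\operatorname{Reg}V$, and $K\le C/r$ there. In particular, sublevel sets of $K$ in $\operatorname{Reg}V$, or in any one component, are closed in $\mathbb R^{m+1}$.

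For each component $\Sigma$ of $\operatorname{Reg}V$, fix $x_\Sigma\in\Sigma$. After passing to a subsequence, define its *growth rate*
$$\lambda=\lim_{i\to\infty}T_i^{-1}\big(\ell_i(x_\Sigma,T_i)-\ell_i(x_\Sigma,0)\big)_+\in[0,\infty].$$

**Lemma 5.** *For Lipschitz $\psi$ with compact support in $\Sigma$,*
$$\lambda\int_\Sigma\psi^2\omega\le3\liminf_i\frac1{T_i}\int_{-1}^{T_i+1}\!\!\int_\Sigma\psi^2E_i\,\omega+\int_\Sigma|\nabla\psi|^2\omega.\tag{10}$$
*If $\lambda<\infty$, then $\Sigma$ is by itself $\omega$-stationary in $\mathbb R^{m+1}$, and $\mathcal H^{m-1}(\overline\Sigma\setminus\Sigma)=0$. Moreover, for Lipschitz $\phi$ with compact support in $\mathbb R^{m+1}$,*
$$\int_\Sigma|A|^2\phi^2\omega\le\int_\Sigma(|\nabla\phi|^2+\lambda\phi^2)\omega,\tag{11}$$
$$\int_\Sigma|\nabla\xi|^2\phi^2\omega\le6\int_\Sigma(|\nabla\phi|^2+\lambda\phi^2)\omega.\tag{12}$$

*Proof. Step 1: test functions supported in $\Sigma$.* On compact subsets of $\Sigma$, equation (8) becomes
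$$\partial_s\ell_i=\omega^{-1}\operatorname{div}(\omega g_i^{-1}\nabla\ell_i)+\langle Y_i,\nabla\ell_i\rangle+E_i,$$
where $g_i\to\mathrm{Id}$ and $Y_i\to0$ uniformly, and $E_i=|A|^2+\langle g_i^{-1}\nabla\ell_i,\nabla\ell_i\rangle$. Since $\Sigma$ is connected, Harnack's inequality for $w_i$ gives, for compact $\Gamma\subset\Sigma$ and large $i$,
$$\ell_i(x,s)\le\ell_i(y,s')+C_\Gamma\qquad(x,y\in\Gamma,\ 1\le s'-s\le4),\tag{13}$$
for times in $[-1,T_i+1]$.

Multiply the equation by $\psi^2\omega$ and integrate over $[-1,T_i+1]$. Then (13) and Young's inequality give (10). Integrate instead over $[1,T_i-1]$, use (13) in the other direction, and complete the square in $\nabla\ell_i$. This gives (11) for $\phi$ compactly supported in $\Sigma$.

By (8), $\Box_\alpha e^{-\xi}\ge-|A|^2e^{-\xi}$. This linear inequality passes to the limit. Thus the locally Lipschitz function $\xi$ on $\Sigma$ satisfies
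$$\omega^{-1}\operatorname{div}(\omega\nabla\xi)\ge|\nabla\xi|^2-|A|^2.$$
Testing with $\phi^2$ and using (11) gives (12) for the same $\phi$.

*Step 2: cutoffs.* Divide $[0,T_i]$ into equal intervals of length between $3$ and $4$. On one of them, $\ell_i(x_\Sigma,\cdot)$ increases by at most $4(\lambda+1)$. Let $I_i$ be its central unit interval. After subtracting a constant, (13) shows that $\ell_i$ is bounded on $\Gamma\times I_i$ for each compact $\Gamma\subset\Sigma$, uniformly for large $i$.

Let $\chi:\mathbb R^2\to[0,1]$ be smooth, equal to $1$ near $(\frac12,\frac12)$, and supported in $[\frac14,\frac34]^2$. Put
$$F_i=\chi\big(\beta(\gamma\ell_i),\ \beta(\gamma(\ell_i-\xi_i))\big).$$
Given $\Gamma$, we have $F_i=1$ on $\Gamma\times I_i$ if $\gamma$ is small. Also $F_i=0$ where $\xi_i>2\gamma^{-1}\log3$. By Lemma 4, $\int_{B_R}|\nabla F_i|^2\le C_R\gamma$ at some time in $I_i$.

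The set $\Sigma\cap\overline B_R\cap\{\xi\le3/\gamma\}$ is compact by (S2). For large $i$, restrict this time slice of $F_i$ to that set and extend by zero. Let $\Gamma$ exhaust $\Sigma$ and let $\gamma\to0$. We obtain functions $0\le F\le1$ on $\Sigma\cap B_R$, each vanishing outside a compact subset of $\Sigma$, with
$$F\to1\ \text{pointwise},\qquad\int_{\Sigma\cap B_R}|\nabla F|^2\to0 .$$
Multiplying test functions and vector fields by $F$ proves stationarity, (11) and (12).

*Step 3: the boundary.* These cutoffs also justify the monotonicity formula with a weight function [Si, §18]. Let $z\in\overline\Sigma$, and let $h\ge0$ be a bounded Lipschitz function of $\xi$ that equals $1$ near $z$. Then
$$c\le r^{-m}\int_{\Sigma\cap B_r(z)}h+\int_0^r\rho^{-m}\int_{\Sigma\cap B_\rho(z)}|\nabla h|\,d\rho.\tag{14}$$
If $\alpha=0$, this holds for all $r$. If $\alpha=1$, take $r\le1$ and let $c$ depend on $|z|$.

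If $z\in\overline\Sigma\setminus\Sigma$, then $\xi\to\infty$ at $z$ by (S2). Use $h=\min(\xi/j,1)$ and let $j\to\infty$. It follows that
$$\int_0^1\rho^{-m}\int_{\Sigma\cap B_\rho(z)}|\nabla\xi|\,d\rho=\infty.$$
By Cauchy–Schwarz, the Radon measure $|\nabla\xi|^2\mathcal H^m\llcorner\Sigma$ has infinite upper $(m-\frac32)$-density at $z$. Such points form an $\mathcal H^{m-3/2}$-null set. ∎

## 5. The neck estimate

In this section $\alpha=0$.

**Lemma 6.** *Given $\kappa>0$, the following holds for all sufficiently large $L$, uniformly over all $\Sigma$ as in Lemma 5 with $\lambda<\infty$ and all $x\in\Sigma$.*

*(a) If $\lambda r^2\le1$ and $r|A(x)|\ge L$, then*
$$\int_{\Sigma\cap B_{5r}(x)\cap\{r|A|\ge L\}}|A|^2\le\kappa\int_{\Sigma\cap B_r(x)\cap\{1/L\le r|A|\le L\}}|A|^2 .$$

*(b) If $\lambda r^2\ge L^2$, then $\int_{\Sigma\cap B_{5r}(x)}|A|^2\le\kappa\lambda r^m$.*

*Proof.* Suppose $\lambda\le1$. By (11) and the Poincaré inequality in the extra variable, $\Sigma\times\mathbb R$ is stable in every unit ball. By (R2), a sequence of such $\Sigma$ subconverges smoothly away from a closed set of dimension at most $m-7$. Also (11) gives $\int_{B_\rho}|A|^2\le C\rho^{m-2}$ for $\rho\le1$. So $|A|^2$ does not concentrate on that set.

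(a) Take $r=1$, $x=0$, and counterexamples with $L\to\infty$. The left side tends to zero. The origin is a singular point of the limit, since $|A(0)|\to\infty$.

Suppose the regular part of the limit were flat in $B_1$. The singular set is too small to disconnect a hyperplane or to contain the intersection of two hyperplanes. So in $B_1$ the limit would be a locally finite disjoint union of hyperplanes, which has no singular point. Hence the limit has nonzero curvature at a regular point of $B_1$. The right side is therefore bounded away from zero, a contradiction.

(b) Scale so that $\lambda=1$, and let $\Pi$ be the tangent projection. For each $\epsilon>0$, the same compactness gives
$$\int_{\Sigma\cap B_1(z)}|A|^2\le\epsilon+C_\epsilon\int_{\Sigma\cap B_2(z)}|\Pi-P|^2$$
for every $z$ and every constant matrix $P$. Indeed, a limit with constant tangent plane is flat.

Take counterexamples $\Sigma_i$ with $x=0$ and $r_i\to\infty$. By Allard's theorem, $\Sigma_i/r_i$ subconverges to a rectifiable varifold. So there is a continuous matrix field $P$ with
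$$\limsup_ir_i^{-m}\int_{\Sigma_i\cap B_{6r_i}}|\Pi(y)-P(y/r_i)|^2\le\epsilon/C_\epsilon .$$
Sum the preceding inequality over a maximal $1$-separated subset of $\Sigma_i\cap B_{5r_i}$. By monotonicity this set has at most $Cr_i^m$ points. We get $\limsup r_i^{-m}\int_{B_{5r_i}}|A|^2\le C\epsilon$, a contradiction for small $\epsilon$. ∎

For a point $Y$ of a flow, let $\varrho(Y)$ be the supremum of those $r$ for which the flow is defined in $Q_r(Y)$ and satisfies $|A|\le1/r$ there.

**Proposition 7.** *There is $p=p(m,\Lambda)$ such that for every $\kappa>0$ there are $b\ge2$ and $T\ge2b$ with the following property. If a flow is defined on $[-T,2T]$ and*
$$\int_{-T}^{2T}\!\!\int_{B_T}H^2\le T^{-2},$$
*then every Jacobi field on it satisfies*
$$\int_0^T\!\!\int_{B_b\cap\mathcal N\cap\{1\le K\le b\}}|A|^2\le\kappa\int_{-T}^{2T}\!\!\int_{B_{2b}\cap\Omega}E,\tag{15}$$
*where*
$$\Omega=\{\varrho\ge1/T\}\cap\big(\{b^{-p}\le\varrho\le b^p\}\cup\{b^{-p}\le|A|\le b^p\}\big).$$

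That $p$ does not depend on $\kappa$ is what will allow us to sum over scales.

*Proof.* It suffices to prove (15) with $C_*\kappa$ in place of $\kappa$, for some $C_*(m,\Lambda)$. Take a large $L$ as in Lemma 6, and then $b$ with $b>L^2/\delta_0$ and $\log b\ge L$.

Suppose there are counterexamples with $T_i\to\infty$. They form a quiet sequence, with limit $V$. By (S1) and (S2), the set
$$Z=\{x\in\operatorname{Reg}V\cap\overline B_b:\ 1\le K\le b,\ |A|\ge\delta_0K\}$$
is compact and nonempty. Moreover, the left side of (15), divided by $T_i$, has upper limit at most $\int_Z|A|^2$.

For compact $\Gamma\subset\operatorname{Reg}V$, put
$$\mathcal E(\Gamma)=\liminf_i\frac1{T_i}\int_{-1}^{T_i+1}\!\!\int_\Gamma E_i\ \ge\int_\Gamma|A|^2 .$$

*Claim.* For each component $\Sigma$ meeting $Z$, there is $r<b$ with the following property. For each $x\in Z\cap\Sigma$ there is a compact $\Gamma_x\subset\Sigma\cap B_r(x)$, whose graphs at times in $[-1,T_i+1]$ lie in $\Omega$ for large $i$, such that
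$$\mathcal E(\Gamma_x)>0,\qquad\int_{Z\cap\Sigma\cap B_{5r}(x)}|A|^2\le C\kappa\,\mathcal E(\Gamma_x).$$

Only finitely many components meet $Z$. On each, choose a maximal disjoint family of the balls $B_r(x)$. The corresponding sets $\Gamma_x$ are all disjoint. Summing the claim then gives a contradiction if $C_*=2C$.

To prove the claim, always include in $\Gamma_x$ a small closed disc about $x$ on which $\delta_0/2\le|A|\le Cb$. This makes $\mathcal E(\Gamma_x)>0$. Let $\lambda$ be the growth rate of $\Sigma$.

*Case 1: $\lambda=\infty$.* Take $r=1$. By (10), the disc has $\mathcal E=\infty$.

*Case 2: $\lambda\le\delta_0^2/L^2$.* Take $r=L/\delta_0$. On $Z$ we have $r|A|\ge L$, so Lemma 6(a) applies. Add to $\Gamma_x$ a compact set carrying half of the integral on its right side. On that set $1/b\le|A|\le1$, as required.

*Case 3: $\delta_0^2/L^2<\lambda<\infty$.* Take $r=L/\sqrt\lambda<b$. For $q\ge2$ put
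$$h=\min\Big\{1,\Big(2-\frac\xi{q\log b}\Big)_+\Big\}.$$
By (S2), $K\le Cb\le b^2$ on $B_{c/b}(x)$, so $h=1$ there. By (12),
$$\int_{\Sigma\cap B_\rho(x)}|\nabla\xi|^2\le C(\rho^{-2}+\lambda)\rho^m .$$
At radius $r/2$, the last term in (14) is therefore at most
$$\frac C{q\log b}\Big(\int_{c/b}^b\frac{d\rho}\rho+r\sqrt\lambda\Big)\le\frac Cq .$$
Fix $q=q(m,\Lambda)$ large. Then $\int_{\Sigma\cap B_{r/2}(x)}h\ge cr^m$.

Let $\psi=h\zeta$, where $\zeta$ is a standard cutoff between $B_{r/2}(x)$ and $B_r(x)$. Since $r^{-2}=\lambda/L^2$ and $\log b\ge L$,
$$\int_\Sigma\psi^2\ge cr^m,\qquad\int_\Sigma|\nabla\psi|^2\le CL^{-2}\lambda r^m .$$
The support of $\psi$ is compact in $\Sigma$ by (S2). Add it to $\Gamma_x$. For large $L$, (10) gives $\mathcal E(\Gamma_x)\ge c\lambda r^m$, and Lemma 6(b) gives the required inequality.

Finally, $K\le b^{2q}$ on $\operatorname{spt}\psi$, so $\varrho\ge cb^{-2q}$ on its graphs by (S2). Also $\varrho\le2b$ there, because $x$ is within distance $b$ and $|A(x)|\ge\delta_0>1/b$. So we may take $p=2q+1$. ∎

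## 6. Limits of flows with an integrable Jacobi field

**Theorem 8.** *Let flows $M^i_t$, $t\ge0$, converge to a Brakke flow $\mu$. Suppose they carry Jacobi fields with*
$$w_i\ge\max(1,K),\qquad\sup_i\iint e^{-t}(1+|x|)^{-m-2}w_i<\infty.\tag{16}$$
*Then $\mu$ has property (iii) of Theorem 1, with $m$ in place of $n$. Moreover, $\{\Theta>1\}$ has parabolic Hausdorff dimension at most $m-1$.*

Translate so that $X_0=(0,t_0)$, and write $\tau=t_0-t=e^{-s}$. We consider only $s\ge s_*$, where $s_*$ is chosen so that $\tau\le\min(1,t_0/4)$. In §§6.1–6.2, constants may also depend on $X_0$ and on the bound (16). We often drop the index $i$.

We begin with three estimates. First, if $Y=(y,t)$, $t\le t_0$ and $r\le\min(1,\varrho(Y))$, then Harnack's inequality on the sheet through $Y$ and (16) give
$$w(Y)\le C\big((1+|y|)/r\big)^{m+2}.\tag{17}$$

Second, for every $W\ge1$,
$$\int_0^{t_0}\!\!\int_{\{w\le W\}}E\,\Phi\le C\log(2W).\tag{18}$$
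Indeed, $f=\log\frac{2w}{1+w/W}$ takes values in $[0,\log2W]$. It is an increasing concave function of $\ell$, with derivative at least $\frac12$ where $w\le W$. So $\Box f\ge\frac12E\,1_{\{w\le W\}}$. Now use (2) and $\iint H_*^2\Phi\le\Lambda$.

Third, let $D(S_0)$ be the total decrease of $\int\Phi\,d\mu_t$ over $s\ge S_0-3$. Then $D(S_0)\to0$ as $S_0\to\infty$. By (2), for every $S$,
$$\limsup_i\iint_{\{S_0-3\le s\le S\}}H_*^2\Phi\le D(S_0).\tag{19}$$

### 6.1 Thin regions have small average mass

Put
$$\sigma=\frac{\sqrt\tau}{1+|x|^2/(8m\tau)},\qquad q_i(s,L)=\int_{M^i_t\cap\{K\sigma>L\}}\Phi .$$

**Lemma 9.** $\displaystyle\lim_{L\to\infty}\limsup_{S\to\infty}\limsup_{i\to\infty}\frac1S\int_{s_*}^Sq_i(s,L)\,ds=0.$

*Proof.* Fix $\kappa$, and take $b,T$ from Proposition 7. We take $L$ large depending on $\kappa$, then $S_0$ large, and then $S\gg S_0$. Let $W=e^{(m+2)S}$.

*Step 1: reduction to necks.* Define
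$$\eta=\big(\log(k\sigma/L)-2\log(1+w/W)\big)_+ .$$
Since $\Box|x|^2=-2m$, we have $\Box\log\sigma\le-1/(4\tau)$. Also $\Box\log(1+w/W)\ge0$. By (4),
$$\Box\eta\le1_{\{\eta>0\}}\Big(C|A|^21_{\mathcal N}-\frac1{4\tau}\Big).$$
Where $\eta>0$, we have $(w/W)^2<k\sigma/L\le w$. Hence $L/\sigma\le K\le W^2$ there, and so $|x|\le CW$. Conversely, $\eta>0$ wherever $K\sigma>16L$ and $w\le W$.

By (16),
$$\int_{s_*}^S\!\int_{\{w>W\}}\Phi\,ds\le Ce^{(m/2+1)S}/W\le C.$$
Since $\eta\le w$, (16) also provides a time $s\in[S_0,S_0+1]$ at which $\int\eta\Phi\le C(S_0)$. Apply (2) to $\eta$ from that time on. This gives
$$\int_{s_*}^Sq_i(s,16L)\,ds\le C(S_0)+C\iint_{\mathcal Z}|A|^2\Phi,\tag{20}$$
where $\mathcal Z=\mathcal N\cap\{L/\sigma\le K\le W^2,\ S_0\le s\le S\}$.

*Step 2: covering the necks.* For $j\ge0$, let $\rho=b^{-j}$ and $\mathcal Z_j=\mathcal Z\cap\{1\le\rho K\le b\}$. These sets cover $\mathcal Z$, and at most $CS$ of them are nonempty. Cover $\mathcal Z_j$ by boxes $P=B_{b\rho}(y)\times[t,t+T\rho^2]$ that are taken from a lattice and meet $\mathcal Z_j$. Put
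$$P'=B_{2b\rho}(y)\times[t-T\rho^2,t+2T\rho^2],\qquad P''=B_{T\rho}(y)\times[t-T\rho^2,t+2T\rho^2].$$
For fixed $j$, the $P'$ have overlap at most $C$, and the $P''$ have overlap at most $C_\kappa$.

At a point of $P\cap\mathcal Z_j$ we have $\rho\le b\sigma/L$. The functions $\log\tau$, $\log\sigma$ and $\log\Phi$ have spatial derivatives bounded by $C/\sigma$ and time derivatives bounded by $C/\sigma^2$. Also $|x|/\tau\le C/\sigma$. So if $L$ is large depending on $\kappa$, then $\tau$, $\sigma$ and $\Phi$ vary on $P''$ by a factor at most $2$, and
$$\iint_{P''}|x|^2/\tau^2\le T^{-2}\rho^m.$$

Suppose $\iint_{P''}H^2>T^{-2}\rho^m$. Then $\iint_{P''}H_*^2\ge T^{-2}\rho^m/4$. As $|A|\le Cb/\rho$ on $\mathcal Z_j$,
$$\iint_{P\cap\mathcal Z_j}|A|^2\Phi\le C_\kappa\iint_{P''}H_*^2\Phi .$$
By (19), all such boxes, over all $j$, contribute at most $C_\kappa S\,(D(S_0)+o(1))$ as $i\to\infty$.

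On every other box, the rescaled Proposition 7 gives
$$\iint_{P\cap\mathcal Z_j}|A|^2\Phi\le C\kappa\iint_{P'\cap\Omega_j}E\,\Phi,$$
where $\Omega_j$ is the set $\Omega$ at scale $\rho$. Each point lies in at most $4p+2$ of the $\Omega_j$. On $P'\cap\Omega_j$ we have $\varrho\ge W^{-2}/T$ and $|x|\le CW$. So (17) gives $w\le W^{4(m+2)}$ there, for large $S$. By (18), these boxes contribute at most $C\kappa S$.

Inserting both bounds in (20) gives
$$\limsup_S\limsup_i\frac1S\int_{s_*}^Sq_i(s,16L)\,ds\le C\kappa+C_\kappa D(S_0).$$
Let $S_0\to\infty$. Since $\kappa$ is arbitrary and $q_i$ decreases in $L$, the lemma follows. ∎

### 6.2 Tangent flows

Let $G$ have upper density greater than $\theta>0$. For each $l\ge1$, choose $L_l$ so that the double upper limit in Lemma 9 is less than $\theta4^{-l-1}$.

Fix $j$. Choose $S_0\ge j$ large, with $D(S_0)\le j^{-2}$. Choose $S$ large with $|G\cap[S_0,S]|>\theta S$, and put $W=e^{(m+2)S}$. Then choose $i=i(j)$ large. Let $N^i_s$ be the rescaled flow, so that $\alpha=1$.

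By Chebyshev's inequality, Lemma 9 and (18), each of the next two conditions fails on a subset of $[S_0,S]$ of measure at most $\theta S/4$. So both hold at some $s_j\in G\cap[S_0,S]$:
$$q_i(s_j,L_l)\le2^{-l}\quad\text{for all }l\le j,\tag{21}$$
$$\int_{s_j-1}^{s_j+j+1}\!\!\int_{N^i_s\cap\{w\le W^2\}}E\,\omega\le Cj/\theta.\tag{22}$$
By (19), the flows $N^{i(j)}_{s_j+s}$ form a quiet sequence with $T_j=j$. Pass to a subsequence with limit $V$.

We can take $i(j)$ so large that the dilations of $M^{i(j)}$ and of $\mu$ by $e^{s/2}$ are within $1/j$ for all $s\in[S_0,S]$, in a metric for weak convergence of space-time measures. Then $\sqrt{-t}\,V$ is the negative-time part of a tangent flow of $\mu$ along $s_j$.

By (21), $K$ is bounded on $N^i_{s_j}\cap B_R$, uniformly in $j\geq l$, outside a set of area $C_R2^{-l}$. By (S2), $\|V\|(B_R\setminus\operatorname{Reg}V)\le C_R2^{-l}$ for every $l$. So $V$ is the sum of the components of $\operatorname{Reg}V$, each with multiplicity one.

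Over a compact subset of $\operatorname{Reg}V$, at the times in (22), the unrescaled flow has $\varrho\ge ce^{-S}$, with $c$ depending on the subset. By (17), $w\le W^2$ there for large $j$. Now (10) and (22) show that every component has finite growth rate.

By Lemma 5, each component is $\omega$-stationary. By monotonicity, only finitely many meet a given ball. Lemma 5 then shows that the singular set of $V$ is $\mathcal H^{m-1}$-null.

The varifold $V\times\mathbb R$ is stationary for the weight $\omega(x)$, that is, for a conformal metric on $\mathbb R^{m+2}$. Its second variation is
$$\int\big(|\nabla\phi|^2-(|A|^2+\tfrac12)\phi^2\big)\omega .$$
By (11) and the Poincaré inequality in the extra variable, it is stable in small balls. By (R2), the singular set of $V$ has dimension at most $m-7$. This proves the first assertion of Theorem 8.

### 6.3 The singular set

Let $\mathcal S=\{\Theta>1\}$. At $X\in\mathcal S$, a tangent flow $\sqrt{-t}\,V$ from §6.2 is not a hyperplane, because it has multiplicity one. So $\dim P\le m-1$ in (R3). If $V$ is a cone, then $P$ lies in its singular set, so $\dim P\le m-7$. In both cases, for every $\gamma\in(0,1)$, the set $\{\Theta\ge\Theta(0)\}\cap\overline Q_2$ of this tangent flow is covered by $C_0\gamma^{1-m}$ open parabolic balls of radius $\gamma$. Here $C_0=C_0(m)$.

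Fix $\gamma,\theta\in(0,1)$. Call $j\in\mathbb N$ *$\delta$-bad at $X$* if
$$\{Y\in Q_{2\gamma^j}(X):\Theta(Y)\ge\Theta(X)-\delta\}$$
cannot be covered by $C_0\gamma^{1-m}$ parabolic balls of radius $\gamma^{j+1}$.

For each $X\in\mathcal S$, there is $\delta>0$ for which the $\delta$-bad integers have upper density less than $\theta$. Otherwise a diagonal choice gives a set $J$ of positive upper density whose elements $j$ are $\delta_j$-bad, with $\delta_j\to0$. Apply §6.2 to
$$G=\bigcup_{j\in J}\big(2j\log(1/\gamma)+[0,1]\big).$$
A subsequence of the dilations by $\gamma^{-j}$, $j\in J$, then converges to a tangent flow of the above kind. By upper semicontinuity of $\Theta$, these $j$ are eventually not $\delta_j$-bad, a contradiction.

Consequently $\mathcal S$ is a countable union of sets $Z$, each contained in a unit parabolic ball and having numbers $\delta,j_0$ such that:

* $\Theta$ oscillates by at most $\delta$ on $Z$;
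* for $X\in Z$ and $l\ge j_0$, at most $\theta l$ integers $j<l$ are $\delta$-bad at $X$.

We finish with the counting argument of quantitative stratification [CHN]. Split $Z$ into at most $2^l$ pieces according to which $j<l$ are bad, and cover each piece inductively. A ball of radius $\gamma^j$ that meets the piece at $X$ lies in $Q_{2\gamma^j}(X)$. It can be replaced by $C_0\gamma^{1-m}$ balls of radius $\gamma^{j+1}$ if $j$ is not bad, and by $C(m)\gamma^{-m-3}$ such balls in any case.

So $Z$ is covered by $C(m)^l\gamma^{-l(m-1+4\theta)}$ balls of radius $\gamma^l$. Therefore
$$\dim\mathcal S\le m-1+4\theta+\frac{\log C(m)}{\log(1/\gamma)} .$$
Letting $\theta,\gamma\to0$ completes the proof of Theorem 8. ∎

## 7. Proof of Theorem 1

**Reduction.** By Sard's theorem, it suffices to treat almost every $a$ in a compact interval $I$ of regular values of $u_0$. Compose $u_0$ with a smooth nondecreasing function that is the identity near $I$ and is locally constant outside a slightly larger compact interval of regular values. This does not change the evolution of the levels in $I$ [ES1]. We may therefore assume that almost all levels of $u_0$ satisfy a uniform bound $\mathcal H^n(\{u_0=a\}\cap B_r(x))\le Cr^n$.

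**Approximation.** Let $u^\varepsilon$ solve
$$\partial_tu^\varepsilon=\Big(\delta_{ij}-\frac{u^\varepsilon_iu^\varepsilon_j}{\varepsilon^2+|Du^\varepsilon|^2}\Big)u^\varepsilon_{ij},\qquad u^\varepsilon(\cdot,0)=u_0 .$$
By [ES1], these functions are smooth and uniformly Lipschitz in space, and they converge locally uniformly to $u$ as $\varepsilon\to0$. For fixed $\varepsilon$ they have bounded derivatives of all orders.

Put $m=n+1$ and $U(x,y,t)=u^\varepsilon(x,t)-\varepsilon y$. The entire graphs $M^{\varepsilon,a}_t=\{U(\cdot,t)=a\}\subset\mathbb R^{m+1}$ move by mean curvature. The coarea formula bounds their initial area in $B_r(x,y)$ by
$$Cr^{m}+\frac1\varepsilon\int_{|a'-a-\varepsilon y|<\varepsilon r}\mathcal H^n(\{u_0=a'\}\cap B_r(x))\,da'\le Cr^m .$$
So their entropy is uniformly bounded, and they are flows in our sense.

The function $w=1/|DU|$ is a constant multiple of the vertical component of the normal. Hence it is a Jacobi field, and $w\ge c>0$. At time zero, Taylor's theorem for $U$ gives $k_\pm\le\|D^2u_0\|_\infty\,w$. Lemma 2 and the maximum principle for bounded subsolutions then give $K\le Cw$ for all time, with $C$ independent of $\varepsilon$. This is the noncollapsing argument of [An], with $w$ in place of $H$.

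For $g=e^{-t}(1+|(x,y)|)^{-m-2}$, the coarea formula gives
$$\int_{\mathbb R}\iint_{M^{\varepsilon,a}}g\,w\ da=\int_0^\infty\!\!\int_{\mathbb R^{m+1}}g<\infty .$$
By Fatou's lemma, for almost every $a$ there is a sequence $\varepsilon_i\to0$ along which a fixed multiple of $w$ satisfies (16). Pass to a limit Brakke flow $\tilde\mu$. Theorem 8 applies to it.

**Parts (i) and (iii).** Discard the countably many $a$ that are local extreme values of $u$ in $\{t>0\}$. Every point of $\{u=a,\ t>0\}$ is then a limit both of points with $u>a$ and of points with $u<a$. By the intermediate value theorem, each point of $\{u=a,\ t>0\}\times\mathbb R$ is a limit of points of $M^{\varepsilon_i,a}$. Conversely, all such limit points lie in $\{u=a\}\times\mathbb R$. So at positive times this set is the support of $\tilde\mu$, and $\Theta\ge1$ on it.

By (R1), $\tilde\mu$ is smooth with multiplicity one outside the closed set $\mathcal S=\{\Theta>1\}$. By Theorem 8, every time slice of $\mathcal S$ is $\mathcal H^m$-null. By the area bounds it carries no mass. Hence
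$$\tilde\mu_t=\mathcal H^m\llcorner(\Gamma_t\times\mathbb R)=\mu_t\times\mathcal L^1\qquad\text{for every }t>0 .$$
It follows that $\mu_t$ is an integral Brakke flow and that $\mathcal S=\mathcal S'\times\mathbb R$, where $\mathcal S'$ is the singular set of $\mu$. Therefore
$$\dim\mathcal S'\le\dim\mathcal S-1\le n-1.$$
Near $t=0$ the level set is the classical smooth flow. This proves (i).

The tangent flows of $\tilde\mu$ are the products of those of $\mu$ with a line. So Theorem 8 also gives (iii).

**Part (ii).** For $\phi\in C_c^2(\mathbb R^{n+1}\times(0,\infty))$, define
$$\mathcal D(\phi)=\int_0^\infty\!\!\int\big(\partial_t\phi+\langle D\phi,\vec H\rangle-\phi|\vec H|^2\big)\,d\mu_t\,dt .$$
Brakke's inequality for time-dependent test functions [L, (B4)] says that $\mathcal D$ is a positive functional. So it is a Radon measure. It vanishes where the flow is smooth, and is thus supported in $\mathcal S'$.

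Testing with the square of a cutoff $\zeta$ gives
$$\mathcal D(Q_r)\le\int\!\!\int\big(|\partial_t\zeta^2|+|D\zeta|^2\big)\,d\mu_t\,dt\le Cr^n .$$
By (i), $\mathcal S'$ has zero $n$-dimensional parabolic Hausdorff measure. So $\mathcal D=0$.

For $\phi\ge0$, the function
$$t\mapsto\mu_t(\phi)-\int_0^t\!\!\int\big(\partial_t\phi+\langle D\phi,\vec H\rangle-\phi|\vec H|^2\big)\,d\mu_{t'}\,dt'$$
is therefore nonincreasing with zero distributional derivative. Hence it is constant for $t>0$, and also at $t=0$ by short-time smoothness. Every test function is a difference of two nonnegative ones, so (ii) follows. ∎
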